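# Sharp stability of the isoperimetric inequality in spaces with nonnegative Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every CD(0,N) space with Euclidean volume growth and N > 2, a set with isoperimetric deficit δ differs from a metric ball by a fraction at most C(N)δ^{1/N} of its measure. The same holds for 1 < N ≤ 2 in essentially non-branching spaces. For N ≥ 2 the exponent 1/N is optimal, in integer dimensions already among smooth manifolds. We also characterize equality in all CD(0,N) spaces, N > 1, without assuming that the space is non-branching or that the set is bounded.

## 1. Introduction

Throughout, $1<N<\infty$, and $(X,d,m)$ is a CD(0,N) space in the sense of Sturm [S], with full support and Euclidean volume growth:
$$\Theta:=\lim_{r\to\infty}r^{-N}m(B_r(x))=\omega_N\,\mathrm{AVR}(X)>0 .$$
The sharp isoperimetric inequality for sets of finite measure reads
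$$P(E)\ge N\Theta^{1/N}m(E)^{1-1/N}. \tag{1.1}$$
For $0<m(E)<\infty$ and $P(E)<\infty$, define the deficit, the model radius and the asymmetry by
$$\delta(E)=\frac{P(E)}{N\Theta^{1/N}m(E)^{1-1/N}}-1,\qquad r_E=\Big(\frac{m(E)}{\Theta}\Big)^{1/N},$$
$$\mathcal A(E)=\inf\Big\{\frac{m(E\triangle B)}{m(E)}:\ B\text{ a metric ball},\ m(B)=m(E)\Big\}.$$

### Known results

Balogh and Kristály [BK] proved (1.1) in all CD(0,N) spaces, after the Riemannian results [AFM, FM, B]. Beyond the smooth setting, equality has been characterized in the following cases.

* Antonelli, Pasqualetto, Pozzetta and Semola [APPS, Theorem 1.1] treated RCD(0,N) spaces with $m=\mathcal H^N$. Equality forces $X$ to be a cone and $E$ to be a ball centred at a tip.
* Cavalletti and Manini [CMa, Theorem 1.4] treated *bounded* sets in *essentially non-branching* CD(0,N) spaces. There $E$ is a ball and $X$ is a cone in a measure-theoretic sense.
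* Antonelli, Pasqualetto, Pozzetta and Violo [APPV, Theorem 1.4] removed the boundedness assumption in RCD(0,N) spaces.

Estimates of the type $\mathcal A\le C\delta^{1/2}$ are known in Euclidean and normed spaces [FuMP, FiMP], and in Euclidean convex cones, with or without homogeneous weights [FI, CGPRS, CPP]. In positive curvature, [CMM] gives a quantitative Lévy–Gromov inequality. To my knowledge, no quantitative form of (1.1) was known for general manifolds with $\mathrm{Ric}\ge0$, and the equality case was open in the full generality of [BK].

### New results

Put
$$\Phi(\delta)=\delta^{1/N}\qquad\text{if $N>2$, or if $X$ is essentially non-branching.}$$
This covers all RCD(0,N) spaces, and so all Riemannian manifolds. In the remaining cases put $\Phi(\delta)=\delta^{1/2}\log(2+1/\delta)$ if $N=2$, and $\Phi(\delta)=\delta^{1/2}$ if $N<2$. In all cases $\Phi(0)=0$.

**Theorem 1 (stability).** There are $C,\delta_0>0$, depending only on $N$, such that every set $E$ of finite perimeter and finite positive measure satisfies
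$$\mathcal A(E)\le C\,\Phi(\delta(E)). \tag{1.2}$$
Moreover, if $\delta(E)\le\delta_0$, there is $y\in X$ such that
$$m\big(E\triangle B_{r_E}(y)\big)\le C\,\Phi(\delta(E))\,m(E), \tag{1.3}$$
$$0\le\Big(\frac{m(B_s(y))}{\Theta}\Big)^{1/N}-s\le C\,\Phi(\delta(E))\max\{s,r_E\}\qquad\text{for all }s>0. \tag{1.4}$$

In particular, the constants do not depend on the asymptotic volume ratio.

**Theorem 2 (optimality).** For every real $N\ge2$ there are an RCD(0,N) space with Euclidean volume growth and subsets $E_i$ such that
$$\delta(E_i)\to0,\qquad \mathcal A(E_i)\ge c(N)\,\delta(E_i)^{1/N}>0 .$$
If $N$ is an integer, the space can be a convex subset of $\mathbb R^N$ with Lebesgue measure. Alternatively, the $E_i$ can then be taken in smooth complete $N$-manifolds $\Sigma_i$ without boundary, with nonnegative sectional curvature and Euclidean volume growth.

Thus the Euclidean exponent $1/2$ fails in every dimension $N>2$.

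**Corollary 3 (rigidity).** In any CD(0,N) space with $\Theta>0$, a set $E$ with $0<m(E)<\infty$ attains equality in (1.1) if and only if there is $y$ such that $E=B_{r_E}(y)$ up to a null set and $m(B_s(y))=\Theta s^N$ for all $s>0$.

In RCD spaces volume cones are metric cones [DG], so [APPS, Theorem 1.1] is recovered from the case $\delta(E)=0$ of Theorem 1. I do not know whether the rate $\delta^{1/N}$ holds in branching spaces with $N\le 2$.

### Method

Transporting $E$ towards a very large ball is an idea of [BK, CMa]. We study the sublevel sets of the quadratic Kantorovich potential. The curvature condition bounds the flux through them from above, and (1.1) bounds their perimeter from below. Playing such bounds against each other is in the spirit of Lions' symmetry argument [L]. Here it produces an almost 1-Lipschitz function that rises from about $0$ to about $r_E$ across $E$ (Section 4). Such a function forces $E$ to almost contain a ball (Section 3). Localization is used only in Section 5, to improve the rate for $N\le2$.

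## 2. Preliminaries

Constants $c,C$ depend only on $N$. We write $\operatorname{lip}f$ for the slope of $f$, and
$$A^s=\{d(\cdot,A)\le s\},\qquad m^+(A)=\liminf_{s\downarrow0}\frac{m(A^s\setminus A)}{s}.$$
The perimeter $P(E)$ is the infimum of $\liminf\int\operatorname{lip}f_i\,dm$ over locally Lipschitz $f_i\to1_E$ in $L^1_{loc}$. Geodesics are parametrized on $[0,1]$, and $\mathrm{ev}_t(\gamma)=\gamma_t$.

Let $H(\mu)=\int\varrho^{1-1/N}dm$, where $\varrho m$ is the absolutely continuous part of $\mu$. The CD(0,N) condition joins any two compactly supported, absolutely continuous probability measures $\mu_0,\mu_1$ by a measure $\Pi$ on geodesics, whose endpoint coupling is optimal for $d^2$, such that
$$H((\mathrm{ev}_t)_\#\Pi)\ge(1-t)H(\mu_0)+tH(\mu_1). \tag{2.1}$$

We use the following known facts. None of them requires non-branching.

**(A)** [S] The space $X$ is proper and geodesic, and $r^{-N}m(B_r(x))$ is nonincreasing in $r$. Hence $m(B_r(x))\ge\Theta r^N$, spheres and points are null, and $m$ is doubling with constant $2^N$. By doubling, the slope of a Lipschitz function vanishes a.e. on each of its level sets.

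**(B)** [R, Theorem 1.1] A weak $(1,1)$-Poincaré inequality holds with constants depending only on $N$. Let $\mathcal M$ be the Hardy–Littlewood maximal operator. By the maximal theorem and [HK, Theorem 3.2], there is $C_0=C_0(N)\ge1$ such that
$$m(\{\mathcal Mf>1\})\le C_0\|f\|_{L^1},\qquad |v(x)-v(x')|\le C_0\,d(x,x')\big(\mathcal M\operatorname{lip}v(x)+\mathcal M\operatorname{lip}v(x')\big)$$
for all $f\in L^1$, all Lipschitz $v$ and all $x,x'$. By [C, Theorem 6.1], every locally bounded upper gradient of a locally Lipschitz function $v$ is at least $\operatorname{lip}v$ a.e.

**(C)** [R, Theorem 1.4] For each $y$ there is a measure $\Pi$ on geodesics starting at $y$ such that $(\mathrm{ev}_1)_\#\Pi=m|_{B_1(y)}$ and $(\mathrm{ev}_t)_\#\Pi\le t^{-N}m|_{B_t(y)}$ for $0<t\le1$.

**(D)** [BK, Theorem 1.1] Every bounded Borel set satisfies $m^+(A)\ge N\Theta^{1/N}m(A)^{1-1/N}$.

We also use the coarea inequality (see [ADG]): for Lipschitz $f\ge0$ with compact support,
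$$\int_0^\infty m^+(\{f\ge t\})\,dt\le\int\operatorname{lip}f\,dm. \tag{2.2}$$
Indeed, $f_s(x)=\max_{\bar B_s(x)}f$ satisfies $\{f_s\ge t\}=\{f\ge t\}^s$ and $\limsup_{s\downarrow 0} (f_s-f)/s\le\operatorname{lip}f$, so (2.2) follows from Fatou's lemma.

The core of the paper is the following normalized statement.

**Proposition 4.** There is $\delta_1(N)>0$ with the following property. Suppose $\Theta=1$, and let $F$ be compact with $m(F)=1$ and $m^+(F)\le N(1+\delta)$, where $0<\delta\le\delta_1$. Then $m(F\triangle B_1(y))\le C\Phi(\delta)$ for some $y\in X$.

We assume its hypotheses until the end of Section 5. Choose $s_j\downarrow0$ realizing $m^+(F)$ and such that
$$\sigma_j:=s_j^{-1}\,m|_{F^{s_j}\setminus F}\rightharpoonup\sigma .$$
Then $\sigma(X)\le N(1+\delta)$. Put $\chi_j=(1-d(\cdot,F)/s_j)_+$. By (A), $(\operatorname{lip}\chi_j)\,m\le\sigma_j$.

For a locally Lipschitz function $f$, define
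$$V(\ell)=m(F\cap\{f\le\ell\}),\qquad p(\ell)=\tfrac1N\,\sigma(\{f\le\ell\}). \tag{2.3}$$

**Lemma 5.** As measures on $\mathbb R$,
$$f_\#\big((\operatorname{lip}f)\,m|_F\big)\ge N\big(V^{1-1/N}-p\big)\,d\ell .$$

*Proof.* Let $0\le\zeta\in C_c(\mathbb R)$ and $Z(\ell)=\int_\ell^\infty\zeta$. The set $\{\chi_jZ(f)\ge Z(\ell)\}$ contains $F\cap\{f\le \ell\}$. So (2.2) and (D), applied to $\chi_jZ(f)$, give
$$N\int\zeta\,V^{1-1/N}d\ell\le\int\chi_j\,\zeta(f)\operatorname{lip}f\,dm+\int Z(f)\,d\sigma_j .$$
Let $j\to\infty$ and use $\int Z(f)\,d\sigma=N\int\zeta p\,d\ell$. ∎

## 3. From an almost 1-Lipschitz function to a ball

Let $u:X\to[0,1]$ be Lipschitz and equal to $1$ outside a compact set. Put
$$e=(\operatorname{lip}u-1)_+,\qquad \mathcal E(r)=\int_{\{u<r\}}e\,dm .$$
By (A), $\mathcal E(r)=\mathcal E(1)$ for $r\ge1$.

**Lemma 6.** There is $c_0(N)>0$ with the following property. Suppose that $0<\eta\le c_0$ and
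$$m(\{u\le2\eta\})\ge\eta^N,\qquad \mathcal E(r)\le c_0r^N\quad\text{for all }r\ge\eta .$$
Then, for some $y\in X$,
$$m(B_1(y)\cap\{u=1\})\le C\eta\,m(\{u<1\})+CI,\qquad\text{where } I=\int_\eta^\infty\frac{\mathcal E(r)}{r^N}\,dr .$$

*Proof.* **Step 1: choice of $y$.** Let $K=16C_0$, $r_k=2^k\eta$, and
$$G_k=\{\mathcal M(e\,1_{\{u<Kr_k\}})\le1\}.$$
The slope of $\min\{u,Kr_k\}$ is at most $1+e\,1_{\{u<Kr_k\}}$ a.e. By (B), this function is $4C_0$-Lipschitz on $G_k$. If $c_0$ is small, (B) also gives
$$m(X\setminus G_k)\le C_0\,\mathcal E(Kr_k)\le2^{-N-2}r_k^N. \tag{3.1}$$
We can therefore choose $y\in G_0$ with $u(y)\le2\eta$. Write $B_r=B_r(y)$ and $d_y=d(y,\cdot)$.

We claim that $u<Kr_k$ on $B_{r_k}\cap G_k$ for all $k\ge0$. For $k=0$ this follows from $2\eta+4C_0\eta<K\eta$. Assume the claim for $k$. By (3.1) and $m(B_{r_k})\ge r_k^N$, there is $x'\in B_{r_k}\cap G_k\cap G_{k+1}$. Then every $x\in B_{r_{k+1}}\cap G_{k+1}$ satisfies
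$$\min\{u(x),Kr_{k+1}\}\le u(x')+12C_0r_k<Kr_{k+1},$$
which proves the claim.

Given $t\ge\eta$, choose $k$ with $r_k/2<t\le r_k$. The claim and (3.1) yield
$$m(B_t\cap\{u\ge2Kt\})\le C_0\,\mathcal E(2Kt). \tag{3.2}$$

**Step 2: comparison of $u$ with $d_y$.** Let $h=(u-d_y)_+$, which vanishes outside $B_1$, and let $J=\int h\,dm$. Take $\Pi$ from (C). For a geodesic $\gamma$ from $y$ to a point of $B_1$, integrate the derivative of the Lipschitz function $t\mapsto\min\{u(\gamma_t),2Kt\}$ over $[\eta,1]$. This gives
$$u(\gamma_1)\le2K\eta+d_y(\gamma_1)+\int_\eta^1\Big(e\,1_{\{u<2Kt\}}+2K\,1_{\{u\ge2Kt\}}\Big)(\gamma_t)\,dt .$$
Integrating the resulting bound for $h(\gamma_1)$ against $\Pi$, and using (C) and (3.2), we get
$$J\le2K\eta\,m(B_1)+C\int_\eta^1t^{-N}\mathcal E(2Kt)\,dt\le C\eta\,m(B_1)+CI. \tag{3.3}$$

**Step 3: the set $A=B_1\cap\{u=1\}$.** By (C),
$$\int\frac{h(\gamma_t)-h(\gamma_1)}{1-t}\,d\Pi\le\frac{t^{-N}-1}{1-t}\,J .$$
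The integrand is uniformly bounded. It is nonnegative if $h(\gamma_1)=0$. Otherwise its lower limit as $t\uparrow1$ is at least $d_y(\gamma_1)(1-\operatorname{lip}u(\gamma_1))$. By Fatou's lemma,
$$\int_{\{h>0\}}d_y\,(1-\operatorname{lip}u)\,dm\le NJ .$$
On $A\subset\{h>0\}$ we have $\operatorname{lip}u=0$ a.e. On the rest of $\{h>0\}$ the integrand is at least $-e$. Hence $\int_Ad_y\,dm\le NJ+\mathcal E(1)$. Adding $\int_A(1-d_y)\,dm\le J$, we obtain
$$m(A)\le(N+1)J+\mathcal E(1).$$
Now use (3.3), $\mathcal E(1)\le(N-1)I$ and $m(B_1)\le m(\{u<1\})+m(A)$. For small $c_0$, the term $C\eta\,m(A)$ is absorbed on the left. ∎

We apply Lemma 6 to functions of the following form.

**Lemma 7.** Let $w\ge0$ be locally Lipschitz and let $u=1-(1-w)_+\chi_j$, so that $u=\min\{w,1\}$ on $F$. If $j$ is large enough, then $m(\{u<1\})\le2$ and, for all $0<r\le1$ and all $y$,
$$\mathcal E(r)\le\int_{F\cap\{w<r\}}(\operatorname{lip}w-1)_+\,dm+\int_{\{w<r\}}(1-w)\,d\sigma_j+\delta, \tag{3.4}$$
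$$m(F\triangle B_1(y))\le2\,m(B_1(y)\cap\{u=1\})+2\delta. \tag{3.5}$$

*Proof.* We have $\{u<r\}\subset F^{s_j}\cap\{w<r\}$ and $\operatorname{lip}u\le\operatorname{lip}w+(1-w)_+\operatorname{lip}\chi_j$. Since $m(F^{s_j}\setminus F)\to0$, the first assertion and (3.4) follow. Since $m(B_1(y))\ge1=m(F)$, we have $m(F\triangle B_1(y))\le2m(B_1(y)\setminus F)$, which gives (3.5). ∎

## 4. Proposition 4 in general CD(0,N) spaces

### 4.1 The potential

Fix $o\in F$ and let $D=\operatorname{diam}F$. For large $R$ put
$$T=\bar B_R(o)\setminus B_{2D+1}(o),\qquad M=m(T),\qquad L=R+D .$$
Then $D+1\le d\le L$ on $F\times T$, and $M/L^N\to1$ as $R\to\infty$. The monotone functions $r\mapsto m(\bar B_{rL+D}(o))/M$ converge to $r^N$, hence uniformly on $[0,1]$. Fix $R$ so large that
$$\frac{M^{1/N}-1}{L}\ge1-\delta,\qquad\frac{m(\bar B_{rL+D}(o))}{M}\le r^N+\delta\quad(0\le r\le1). \tag{4.1}$$

Let $\pi$ be a $d^2$-optimal coupling of $m|_F$ and $m|_T/M$. By Kantorovich duality there is $\psi\in C(T)$ such that, with
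$$\phi(x)=\max_{z\in T}\Big(\psi(z)-\frac{d(x,z)^2}{2L}\Big)\qquad(x\in X),$$
the plan $\pi$ is concentrated on the compact set $\Gamma\subset F\times T$ of pairs attaining the maximum. The function $\phi$ is locally Lipschitz. Put $g=\operatorname{lip}\phi$.

Let $(x,z)\in\Gamma$. Then
$$\phi(x')-\phi(x)\ge\frac{d(x,z)^2-d(x',z)^2}{2L}\qquad\text{for all }x'\in X. \tag{4.2}$$
So the descending slope of $\phi$ at $x$ is at most $d(x,z)/L$. Moving $x'$ along a geodesic towards $z$ shows that $g(x)\ge d(x,z)/L$. The descending slope of a locally Lipschitz function is an upper gradient, so by (B) it equals $g$ a.e. We obtain a form of the metric Brenier theorem of [AGS]: there is a Borel set $F_0\subset F$ of full measure such that
$$g(x)=d(x,z)/L\in[1/L,1]\qquad\text{whenever }x\in F_0,\ (x,z)\in\Gamma. \tag{4.3}$$

By (4.1) and (4.3), $m(F\cap\{g\le t\})\le t^N+\delta$ for $0\le t\le 1$. Hence every Borel set $G\subset F$ of measure $r^N$ satisfies
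$$\int_Gg\,dm\ge\int_0^r(r^N-t^N-\delta)\,dt=\frac N{N+1}r^{N+1}-\delta r. \tag{4.4}$$

Let $V$ and $p$ be given by (2.3) with $f=\phi$.

**Lemma 8.** As measures on $\mathbb R$,
$$\phi_\#(g^2\,m|_F)\le N(V-p+2\delta)\,d\ell .$$

*Proof.* Let $0<t<1$ and $s=tL$. For a compact set $S\subset F_0$ of positive measure, let $S_t$ be the compact set of all points $\gamma_t$, where $\gamma$ is a geodesic with $\gamma_0\in S$ and $(\gamma_0,\gamma_1)\in\Gamma$.

The plan $\pi|_{S\times T}/m(S)$ has marginals $\mu_0=m|_S/m(S)$ and $\mu_1\le m/(M\,m(S))$. Thus
$$H(\mu_0)=m(S)^{1/N},\qquad H(\mu_1)\ge(M\,m(S))^{1/N}.$$
Any coupling of $\mu_0,\mu_1$ has $d^2/(2L)$-cost at least $\int\psi\,d\mu_1-\int\phi\,d\mu_0$, with equality exactly when it is concentrated on $\Gamma$. Since one such coupling exists, *every* optimal coupling is concentrated on $\Gamma$. The intermediate measure in (2.1) is therefore carried by $S_t$, and Jensen's inequality bounds its value of $H$ by $m(S_t)^{1/N}$. By (4.1),
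$$m(S_t)\ge(1-t+tM^{1/N})^Nm(S)\ge(1+(1-\delta)s)^Nm(S). \tag{4.5}$$
For the geodesics defining $S_t$, (4.2) and (4.3) give
$$\gamma_t\in F^s,\qquad\phi(\gamma_t)\ge\phi(\gamma_0)+s(1-t/2)\,g(\gamma_0)^2 .$$

Let $0\le\zeta\in C_c(\mathbb R)$ and $\omega(\ell)=\int_{-\infty}^\ell\zeta$. If $\omega(\phi+s(1-t/2)g^2)>a$ on $S$, then $\omega(\phi)>a$ on $S_t$. So (4.5), inner regularity and integration over $a>0$ yield
$$(1+(1-\delta)s)^N\int_F\omega\big(\phi+s(1-t/2)g^2\big)\,dm\le\int_{F^s}\omega(\phi)\,dm .$$
Subtract $\int_F\omega(\phi)\,dm$, divide by $s=s_j$, and let $j\to\infty$:
$$\int_F\zeta(\phi)g^2\,dm\le\int\omega(\phi)\,d\sigma-N(1-\delta)\int_F\omega(\phi)\,dm .$$
By Fubini, the right side is at most
$$N\int\zeta\,\big[1+\delta-p-(1-\delta)(1-V)\big]\,d\ell\le N\int\zeta\,(V-p+2\delta)\,d\ell. \qquad∎$$

### 4.2 Estimates on level sets

Since $g\ge1/L$ a.e. on $F$, Lemma 8 shows that $\phi_\#(g^km|_F)=a_k\,d\ell$ with bounded densities $a_k$, for $k=0,1,2$. In particular $V$ is Lipschitz. Put
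$$\rho=V^{1/N},\qquad U=\rho\circ\phi:X\to[0,1],\qquad\ell_t=\max\rho^{-1}(t)\quad(0<t<1).$$
Then $\{U\le t\}=\{\phi\le\ell_t\}$, and this set meets $F$ in measure $t^N$. The map $t\mapsto\ell_t$ pushes $Nt^{N-1}dt$ forward to $a_0\,d\ell$, and $\phi=\ell_U$ a.e. on $F$. So any statement valid for a.e. $\ell$ holds at $\ell_t$ for a.e. $t$, and $a_k(\ell_t)>0$ for a.e. $t$. Define
$$\bar g(t)=\frac{a_1(\ell_t)}{a_0(\ell_t)},\qquad\hat g(t)=\frac{a_2(\ell_t)}{a_1(\ell_t)},\qquad\bar p(t)=p(\ell_t)=\tfrac1N\sigma(\{U\le t\}).$$
Under the probability measure $m|_F$, the conditional means of $g$ and $g^2$ given $U=t$ are $\bar g$ and $\bar g\hat g$. Hence $0<\bar g\le\hat g\le1$.

Lemmas 5 and 8 say that, for a.e. $t$,
$$a_1(\ell_t)\ge N(t^{N-1}-\bar p),\qquad0\le a_2(\ell_t)\le N(t^N-\bar p+2\delta). \tag{4.6}$$
Multiplying the first inequality by $\hat g$ and comparing with the second gives the key estimate
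$$(\hat g-t)\,t^{N-1}+(1-\hat g)\,\bar p\le2\delta. \tag{4.7}$$
In the opposite direction, (4.4) with $G=F\cap\{U\le r\}$ gives
$$\int_0^r(t-\bar g)\,t^{N-1}dt\le\delta r\qquad(0<r\le1). \tag{4.8}$$
Integrate (4.7) and add (4.8):
$$\int_0^r\Big[(\hat g-\bar g)\,t^{N-1}+(1-\hat g)\,\bar p\Big]dt\le3\delta r. \tag{4.9}$$
Both terms in the bracket are nonnegative. From (4.7) and (4.8) we also get
$$(\bar g-t)_+t^{N-1}\le(\hat g-t)_+t^{N-1}\le2\delta,\qquad\int_0^r(t-\bar g)_+t^{N-1}dt\le3\delta r. \tag{4.10}$$

**Lemma 9.** We have
$$\int(1-U)^2d\sigma\le14N\delta, \tag{4.11}$$
$$\int_{F\cap\{U\le r\}}(g-U)_+\,dm\le Cr\sqrt{\delta r^N}\qquad(\delta^{1/N}\le r\le1). \tag{4.12}$$

*Proof.* By (4.6), $\bar p\le t^N+2\delta$. Together with (4.10), this gives
$$(1-t)\bar p\le(1-\hat g)\bar p+(\hat g-t)_+(t^N+2\delta)\le(1-\hat g)\bar p+4\delta .$$
Since $\int(1-U)^2d\sigma=2N\int_0^1(1-t)\bar p\,dt$, (4.11) follows from (4.9).

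Let $G=F\cap\{U\le r\}$. By (4.10), $\int_G(\bar g(U)-U)_+\,dm\le2N\delta r$. As $\delta\le r^N$, it follows that $\int_G\bar g(U)\,dm\le Cr^{N+1}$. By (4.9),
$$\int_G\frac{(g-\bar g(U))^2}{\bar g(U)}\,dm=N\int_0^r(\hat g-\bar g)\,t^{N-1}dt\le3N\delta r .$$
Cauchy–Schwarz gives $\int_G|g-\bar g(U)|\,dm\le Cr\sqrt{\delta r^N}$. Since $\delta\le\sqrt{\delta r^N}$, (4.12) follows. ∎

### 4.3 The almost 1-Lipschitz function

Let $\eta=\Lambda\delta^{1/N}$. We will choose $\Lambda=\Lambda(N)\ge1$ large, and then $\delta_1$ so small that $\eta\le \min\{c_0,1/4\}$. Until $\Lambda$ is fixed, constants are independent of it. Define
$$w=W\circ\phi,\qquad W(\ell)=2\eta+\int_{\ell_\eta}^{\max\{\ell,\ell_\eta\}}\frac{d\ell'}{\rho(\ell')} .$$
Then $w$ is locally Lipschitz, and
$$m(F\cap\{w\le2\eta\})=\eta^N,\qquad\operatorname{lip}w\le\frac gU\,1_{\{U\ge\eta\}}. \tag{4.13}$$

We claim that $w\ge U$ on $X$ if $\Lambda$ is large. It suffices to show $W(\ell)\ge\rho(\ell)$ for $\ell>\ell_\eta$. Changing variables,
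$$W(\ell)\ge2\eta+\int_\eta^{\rho(\ell)}\frac{Nt^{N-2}}{a_0(\ell_t)}\,dt .$$
By (4.6), $a_0(\ell_t)\,\bar g^2\le a_2(\ell_t)\le N(t^N+2\delta)$. Using $x^2/b\ge2x-b$, we find
$$\frac{Nt^{N-2}}{a_0(\ell_t)}\ge\frac{(\bar g/t)^2}{1+2\delta t^{-N}}\ge1-2t^{-N}\Big[(t-\bar g)_+t^{N-1}+\delta\Big].$$
By (4.10), the subtracted term has integral at most $C\delta(2^k\eta)^{1-N}$ over $[2^k\eta,2^{k+1}\eta]\cap[0,1]$. The sum over $k\ge0$ is at most $C\delta\eta^{1-N}=C\Lambda^{-N}\eta$, which is at most $\eta$ for large $\Lambda$. Thus $W(\ell)\ge2\eta+(\rho(\ell)-\eta)-\eta=\rho(\ell)$, as claimed.

Let $\eta\le r\le1$. Use the claim and (4.13), and sum (4.12) over dyadic ranges of $U$:
$$\int_{F\cap\{w<r\}}(\operatorname{lip}w-1)_+\,dm\le\int_{F\cap\{\eta\le U<r\}}\frac{(g-U)_+}{U}\,dm\le C\sqrt{\delta r^N}.$$
By the claim and (4.11), $\int(1-w)_+^2\,d\sigma_j\le15N\delta$ for large $j$. So the second integral in (3.4) is at most $C\delta$ for $r\le1/2$, and at most $C\sqrt\delta$ for all $r\le1$. The function $u$ of Lemma 7 therefore satisfies
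$$\mathcal E(r)\le C\sqrt{\delta\min\{r,1\}^N}\le C\Lambda^{-N/2}r^N\qquad(r\ge\eta).$$

Fix $\Lambda$ so large that Lemma 6 applies. With (3.5), it gives a point $y$ such that
$$m(F\triangle B_1(y))\le C\delta^{1/N}+C\sqrt\delta\,\Big(1+\int_\eta^1r^{-N/2}dr\Big).$$
The right side is at most $C\delta^{1/N}$ if $N>2$, at most $C\sqrt\delta\log(2+1/\delta)$ if $N=2$, and at most $C\sqrt\delta$ if $N<2$. This proves Proposition 4, apart from the better rate claimed for essentially non-branching spaces with $N\le2$.

## 5. Proposition 4 in essentially non-branching spaces

Assume now that $X$ is essentially non-branching. Keep $T,M,L$ from Section 4.1. Let $\varphi$ be a 1-Lipschitz maximizer of $M^{-1}\int_T\varphi\,dm-\int_F\varphi\,dm$. For a.e. $z\in T$ there is $x\in F$ with $\varphi(z)-\varphi(x)=d(x,z)\ge D+1$. Hence
$$\varphi\ge\max_F\varphi+1\quad\text{a.e. on }T. \tag{5.1}$$

We use the localization theorem of Cavalletti and Mondino, which extends that of Klartag [K]. See [CM1, Theorem 5.1], and [CM2, Section 3] and [CMa, Section 2] for infinite measures. It provides a set $\mathcal T$, containing $F\cup T$ up to a null set, and a disintegration $m|_{\mathcal T}=\int m_\alpha\,d\mathfrak q(\alpha)$ such that, for a.e. $\alpha$:

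* $m_\alpha=(\gamma_\alpha)_\#(N\varrho_\alpha^{N-1}d\ell)$, where $\gamma_\alpha$ is an isometric embedding of an interval and $\varphi(\gamma_\alpha(\ell))=\ell$;
* $\varrho_\alpha\ge0$ is concave;
* $m_\alpha(T)=M\,m_\alpha(F)$.

Discard the indices with $m_\alpha(F)=0$ and normalize the others by $m_\alpha(F)=1$. Then $\mathfrak q$ is a probability measure, and $\int m_\alpha\,d\mathfrak q\le m$, with equality on $F$.

Let $V,p$ be given by (2.3) with $f=\varphi$. The disintegration shows that $V$ is absolutely continuous. Add a constant to $\varphi$ so that $V(0)=\delta$, and put $w=\varphi_+$.

**Lemma 10.** If $R$ is large enough, then $\int(1-w)_+^N\,d\sigma\le C\delta$.

*Proof.* Fix $\alpha$ and write
$$b=\sup\gamma_\alpha^{-1}(F),\qquad k=\varrho_\alpha(b),\qquad v=m_\alpha(F\cap\{\varphi\le0\}),\qquad \xi=(1-b_+)_+^N .$$
By (5.1), $b$ is an interior point of the interval, and $m_\alpha|_T$ is carried by the parameters in $[b,b+L]$. Put $\tau=(N+1)\delta+v$. We claim that
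$$k^{N-1}\ge(1+\xi)^{1-1/N}-\tau. \tag{5.2}$$

This is clear if $k>2$, so assume $k\le2$. If $\varrho_\alpha$ had a supergradient smaller than $1-\delta$ at $b$, then
$$M\le N\int_0^L(2+(1-\delta)t)^{N-1}dt=\big((1-\delta)^{N-1}+o(1)\big)L^N .$$
This is false for large $R$, independently of $\alpha$. So $\varrho_\alpha(b-t)\le k-(1-\delta)t$ for $t\ge0$. Integrating over all parameters below $b$, and then over the positive ones, gives
$$1\le\frac{k^N}{1-\delta},\qquad1-v\le\frac{k^N-(k-b_+)_+^N}{1-\delta}.$$
The first inequality gives $k\ge1-\delta$, so $(k-b_+)_+^N\ge\xi-N\delta$. The second then gives $k^N\ge1+\xi-\tau$. This implies (5.2), because $(a-\tau)_+^\beta\ge a^\beta-\tau$ for $a\ge1$ and $0<\beta<1$.

Let $\Psi(\ell)=\big(1+(1-\ell_+)_+^N\big)^{-(1-1/N)}$. By (5.2), $\Psi(b)k^{N-1}\ge1-\tau$. The parameters in $(b,b+s_j)$ are mapped into $F^{s_j}\setminus F$. Since $\int v\,d\mathfrak q=\delta$, Fatou's lemma gives
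$$\int\Psi(\varphi)\,d\sigma=\lim_j\int\Psi(\varphi)\,d\sigma_j\ge N\int(1-\tau)\,d\mathfrak q=N\big(1-(N+2)\delta\big).$$
Subtract this from $\sigma(X)\le N(1+\delta)$ and use $1-\Psi(\varphi)\ge c\,(1-w)_+^N$. ∎

By Lemma 10, $p\le C\delta$ on $[0,1/2]$, while $V\ge\delta$ there. For small $\delta$, Lemma 5 thus gives $V'\ge\frac N2V^{1-1/N}$ a.e. on $[0,1/2]$. Consequently
$$m(F\cap\{w\le2\eta\})=V(2\eta)\ge\eta^N\qquad(0<\eta\le1/4).$$

Let $u$ be as in Lemma 7. The first integral in (3.4) vanishes, because $w$ is 1-Lipschitz. For large $j$, Lemma 10 and Hölder's inequality give
$$\mathcal E(r)\le C\delta\quad(r\le1/2),\qquad\mathcal E(r)\le C\delta^{1/N}\quad(r>0).$$
So Lemma 6 applies with $\eta=\Lambda\delta^{1/N}$, if $\Lambda(N)$ is large and $\delta_1$ is small. With (3.5), it yields
$$m(F\triangle B_1(y))\le C\big(\eta+\delta\eta^{1-N}+\delta^{1/N}\big)\le C\delta^{1/N}.$$
This completes the proof of Proposition 4. ∎

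## 6. Proofs of Theorem 1 and Corollary 3

As in [ADG], there are compact sets $F_i$ with
$$m(F_i\triangle E)\to0,\qquad\limsup_i m^+(F_i)\le P(E).$$
To construct them, truncate an optimal sequence for $P(E)$ to $[0,1]$, and multiply it by a 1-Lipschitz cutoff equal to $1$ on $B_k(o)$. In the limit the cutoff costs at most $m(E\setminus B_k(o))$. A diagonal argument gives compactly supported Lipschitz $f_i\to1_E$ in $L^1$ with $\int\operatorname{lip}f_i\,dm\to P(E)$. By (2.2) we may take $F_i=\{f_i\ge t_i\}$ for suitable $t_i\in(\tau_i,1-\tau_i)$, where $\tau_i\to0$ and $\|f_i-1_E\|_{L^1}/\tau_i\to0$.

Suppose $\delta(E)\le\delta_0<\delta_1$. Apply Proposition 4 to $F_i$ in the space $(X,d/r_{F_i},m/m(F_i))$, with suitable positive numbers $\delta^{(i)}\to\delta(E)$. We obtain points $y_i$ with
$$m\big(F_i\triangle B_{r_{F_i}}(y_i)\big)\le C\Phi(\delta^{(i)})\,m(F_i).$$
If $\delta_0$ is small, these balls eventually contain at least half of the measure of $E$, so the $y_i$ stay bounded. Spheres are null, so any limit point $y$ satisfies (1.3).

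The ball centred at $y$ with measure $m(E)$ differs from $B_{r_E}(y)$ by measure at most $m(E\triangle B_{r_E}(y))$. This gives (1.2) when $\delta(E)\le\delta_0$. Otherwise (1.2) follows from $\mathcal A\le2$.

Let $v(s)=(m(B_s(y))/\Theta)^{1/N}$. By (A), $v$ is locally Lipschitz, and $v(s)/s$ is nonincreasing and at least $1$. By (D), $v'\ge1$ a.e., so $v(s)-s$ is nondecreasing. By (1.3), $v(r_E)\le(1+C\Phi(\delta(E)))\,r_E$. The two monotonicities give (1.4) for $s\ge r_E$ and for $s\le r_E$, respectively. This proves Theorem 1.

The case $\delta(E)=0$ is the "only if" part of Corollary 3. Conversely, if $m(B_s(y))=\Theta s^N$ for all $s$, then $P(B_r(y))\le m^+(B_r(y))=N\Theta r^{N-1}$, so equality holds in (1.1). ∎

## 7. Proof of Theorem 2

Removing the tip of a cone at scale $\varepsilon$ creates a deficit of order $\varepsilon^N$, while every remaining centre lies at distance at least of order $\varepsilon$ from the tip.

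**Convex examples.** Let $2\le n\le N$ be an integer, with $n=N$ if $N$ is an integer. On $Q=[0,\infty)^n$ put $\lambda(x)=\sum_i x_i$ and $m=\kappa\lambda^{N-n}dx$, where $\kappa$ is chosen so that $m(Q\cap B_1(0))=1$. Let
$$X_\varepsilon=Q\cap\{\lambda\ge\varepsilon\},\qquad E_\varepsilon=X_\varepsilon\cap B_1(0).$$
The set $X_\varepsilon$ is convex and $\lambda$ is affine, so $X_\varepsilon$ is an RCD(0,N) space. It has $\Theta=1$. For small $\varepsilon$ we have $P(E_\varepsilon)=N$ and $m(E_\varepsilon)=1-c\varepsilon^N$. Thus $0<\delta(E_\varepsilon)\le C\varepsilon^N$.

We claim that every Euclidean ball $B_s(y)$ satisfies
$$m\big(Q\cap B_2(0)\cap(B_s(y)\triangle B_1(0))\big)\ge c\min\{1,\,|y|+|s-1|\}. \tag{7.1}$$
For $(y,s)$ near $(0,1)$, the boundary of $B_s(y)$ is the polar graph $r=s+y\cdot\theta+O(|y|^2)$. So the left side is at least
$$c\int_{\mathbb S^{n-1}\cap Q}|s-1+y\cdot\theta|\,d\theta-C|y|^2 .$$
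As $n\ge2$, the integral is a norm of $(y,s-1)$, which proves (7.1) near $(0,1)$. A sequence of balls whose parameters stay away from $(0,1)$ subconverges in $L^1_{loc}$ to another ball, a half-space, $\emptyset$ or $\mathbb R^n$. None of these agrees with $B_1(0)$ in $Q\cap B_2(0)$. This proves (7.1).

Every $y\in X_\varepsilon$ has $|y|\ge\varepsilon/\sqrt n$. By (7.1), $\mathcal A(E_\varepsilon)\ge c\varepsilon-C\varepsilon^N\ge c\varepsilon/2$. The spaces $X_\varepsilon$ are all rescalings of $X_1$, and $\delta$ and $\mathcal A$ are invariant under rescaling $d$ and $m$. So the examples live in a single space.

(For $1<N<2$, the choice $n=1$ shows that the exponent $1/N$ in (1.3) is optimal as well. Every ball of radius $r=r_{E_\varepsilon}$ then has measure at least $(r+\varepsilon)^N-\varepsilon^N\ge m(E_\varepsilon)+c\varepsilon$.)

**Smooth examples.** Let $n=N$, use Lebesgue measure, and fix $\varepsilon$. Mollify the distance from $X_\varepsilon\times\{0\}$ in $\mathbb R^{N+1}$ with a radial kernel supported in $B_\tau(0)$, and call the result $f_\tau$. Then $\Sigma_\tau=\{f_\tau=2\tau\}$ is a smooth complete convex hypersurface, so it has nonnegative sectional curvature.

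It is symmetric under reflection in $\mathbb R^N\times\{0\}$. It consists of two flat convex sheets $Y_\tau\times\{\pm2\tau\}$, where $Y_\tau=\{x:\bar B_\tau(x)\subset X_\varepsilon\}$, and a rim lying within distance $C\tau$ of $\partial X_\varepsilon\times\{0\}$. The rim has two properties.

* Its volume in the ambient ball of radius $R\ge1$ is $O(\tau R^{N-1})$. Indeed, that part is covered by $O((R/\tau)^{N-1})$ balls of radius $C\tau$, and each of them meets a convex hypersurface in volume $O(\tau^N)$.
* Each point of its upper half is within intrinsic distance $C\tau$ of the upper sheet. Indeed, the vertical 2-plane through the point and a nearby point of the sheet cuts out a monotone arc joining them.

It follows that $\Theta(\Sigma_\tau)=2\Theta(X_\varepsilon)$. By the coarea formula there is $r_\tau\in(1,1+\sqrt\tau)$ such that $E^\tau=\Sigma_\tau\cap\{|z|<r_\tau\}$ has perimeter at most $2P(E_\varepsilon)+o(1)$ as $\tau\to0$. Its volume tends to $2|E_\varepsilon|$. Hence $\delta(E^\tau)\le C\varepsilon^N$ for small $\tau$.

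Consider any intrinsic ball. By symmetry, assume that its centre lies in the upper half. Its trace on the upper sheet agrees over $B_2(0)$, up to volume $O(\tau)$, with a Euclidean ball centred in $X_\varepsilon$. So (7.1) gives $\mathcal A(E^\tau)\ge c\varepsilon$ for small $\tau$. In particular $\delta(E^\tau)>0$, by Theorem 1. Taking $\varepsilon_i\to0$, and $\tau_i$ small in terms of $\varepsilon_i$, finishes the proof. ∎
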